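\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\swapnumbers
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\iso}{iso}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\re}{Re}
\newcommand{\R}{\mathbb R}
\newcommand{\W}{\mathcal W}
\newcommand{\DD}{\mathbb D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cB}{\mathcal B}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\dd}{\,\mathrm d}

\title{The Willmore problem under isoperimetric constraint\\ in large genus}
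\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We describe the minimisers of the Willmore energy with prescribed isoperimetric ratio as the genus $g$ tends to infinity. For every ratio, their energy lies below $8\pi$ by an amount of exact order $1/g$, and they subconverge to two intersecting round spheres or to an inverted Scherk surface. We identify the coefficient of $1/g$ for all but countably many ratios. For every sufficiently large ratio it is given by an elementary formula, and the limit consists of two congruent spheres. These results follow from a sharp asymptotic lower bound for the energy of arbitrary surfaces of large genus.
\end{abstract}

\section{Introduction}

Let $f$ be an immersion of a closed connected oriented surface into $\R^3$, with area measure $\mu$ and mean curvature $H$ (the trace of the second fundamental form $A$). Its Willmore energy and isoperimetric ratio are
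\[
 \W(f)=\frac14\int H^2\dd\mu,\qquad \iso(f)=\frac{\area(f)}{\vol(f)^{2/3}}.
\]
We also use the reduced volume $v=\sqrt{36\pi}\,\iso^{-3/2}$, which equals $1$ for round spheres.

\begin{problem}[Isoperimetric constrained Willmore problem]\label{prob}
Given an integer $g\geq0$ and $\sigma>\sqrt[3]{36\pi}$, determine
\[
 \beta_g(\sigma)=\inf\{\W(f): f\text{ has genus }g,\ \iso(f)=\sigma\}
\]
and the surfaces which attain this value.
\end{problem}

This is the simplest of the models for lipid membranes due to \textsc{Canham} \cite{Ca} and \textsc{Helfrich} \cite{He}. Its existence theory is complete. \textsc{Schygulla} \cite{Sy} treated spheres. Continuing work of \textsc{Keller-Mondino-Rivi\`ere} \cite{KMR}, \textsc{Mondino-Scharrer} \cite{MS} showed that $\beta_g$ is non-decreasing, and that it is attained by a smooth embedding wherever it is less than $8\pi$. This bound was verified by \textsc{Scharrer} \cite{Sc} for tori and by \textsc{Kusner-McGrath} \cite{KM} in every genus. The present paper concerns the energy and the shape of the minimisers when $\sigma$ is fixed and $g$ is large.

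For $\theta\in(0,\pi/2]$, consider two planes meeting at the angle $\theta$, and the singly periodic Scherk surfaces whose wings are parallel to such planes. Let $\cK_\theta$ be the family of their images under inversions centred off the surface. Each member of $\cK_\theta$ encloses the points separated from infinity by an odd number of sheets, and thus has an isoperimetric ratio. Put
\begin{align*}
 \Theta(\sigma)&=\sup\{\theta:\ \iso(K)\geq\sigma\text{ for some }K\in\cK_\theta\},\\
 \Ent(\theta)&=-\sin^2\tfrac\theta2\,\log\sin^2\tfrac\theta2-\cos^2\tfrac\theta2\,\log\cos^2\tfrac\theta2 .
\end{align*}
The function $\Theta$ is positive (Lemma~\ref{lem:volume}) and non-increasing. Hence it agrees with its right limit $\Theta(\sigma+)$ outside a countable set.

\begin{theorem}\label{thm:canham}
Fix $\sigma>\sqrt[3]{36\pi}$, and let $f_g$ be minimisers for Problem~\ref{prob}.
\begin{enumerate}
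\item[(i)] All accumulation points of $g\,(8\pi-\beta_g(\sigma))$ lie between $4\pi\Ent(\Theta(\sigma+))$ and $4\pi\Ent(\Theta(\sigma))$. After translation and scaling, every subsequence of $(f_g)$ subconverges as varifolds to some $K\in\cK_\theta$ with $\iso(K)=\sigma$ and $\Theta(\sigma+)\leq\theta\leq\Theta(\sigma)$.
\item[(ii)] There is $\sigma_0$ such that the following holds for all $\sigma\geq\sigma_0$. Define $a\in(0,1/\sqrt2)$ by
\begin{equation}\label{eq:cubic}
 3a-a^3=2\sqrt2\,v,\qquad v=\sqrt{36\pi}\,\sigma^{-3/2}.
\end{equation}
Then
\[
 \beta_g(\sigma)=8\pi+\frac{4\pi}{g}\Bigl(a^2\log a^2+(1-a^2)\log(1-a^2)\Bigr)+o\Bigl(\frac1g\Bigr).
\]
Scaled to area $8\pi$, the $f_g$ converge up to rigid motions to two unit spheres whose centres have distance $2a$.
\end{enumerate}
\end{theorem}

We now relate this theorem to earlier work on the free and the constrained problems. Let $\boldsymbol\beta_g$ be the infimum of $\W$ in genus $g$ without constraint. It is attained, by \textsc{Simon} \cite{Si} and \textsc{Bauer-Kuwert} \cite{BK}, and \textsc{Kuwert-Li-Sch\"atzle} \cite{KLS} proved that $\boldsymbol\beta_g\to8\pi$. The work closest to ours is that of \textsc{Heller-Heller} \cite{HH}. They show that for large $g$ the Lawson surface $\xi_{1,g}$ attains $\boldsymbol\beta_g$, and that its constant mean curvature deformations minimise $\W$ in their conformal classes. The function $\Ent$ is known from the energy expansion of these deformations by \textsc{Heller-Heller-Traizet} \cite{HHT}.

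M\"obius images of free minimisers solve Problem~\ref{prob} as long as they reach the ratio $\sigma$. For larger $\sigma$ the constraint raises the energy. There, minimisers have been described for fixed $g$ and $\sigma\to\infty$, when they approach a double sphere with catenoidal necks \cite{Sy,KL,SSW}. Theorem~\ref{thm:canham} shows that the other order of limits gives a different shape: two spheres which cross along a circle. It is a consequence of the following inequality, in which the surfaces need not satisfy any equation.

\begin{theorem}\label{thm:main}
Let $f_k$ be embeddings of genus $g_k\to\infty$ with $\W(f_k)<8\pi$. Along a subsequence, suitable M\"obius images of $f_k$ converge as varifolds to two great spheres in $\mathbb S^3$ meeting at an angle $\theta\in[0,\pi/2]$, and
\begin{equation}\label{eq:main}
 \limsup_{k\to\infty}g_k\bigl(8\pi-\W(f_k)\bigr)\leq4\pi\Ent(\theta).
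\end{equation}
Suppose in addition that $\liminf g_k(8\pi-\W(f_k))>0$. Then the $f_k$ themselves, translated and scaled, subconverge with their enclosed volumes to a round sphere or to a member of $\cK_\theta$.
\end{theorem}

The constant in \eqref{eq:main} is sharp for every $\theta$, see Lemma~\ref{lem:comparison}. In the proof, the handles behave like a string along the intersection circle, with a tension $U^2$ proportional to their size. The first variation formula bounds the energy they save by $\int(U^2-4U'^2)$, and their number is at most a multiple of $\int U^{-2}$. The product of these integrals is controlled by the functional form of the planar Blaschke--Santal\'o inequality. The main work is to compare the tension with the size of a single handle, uniformly as $\theta\to0$. This is done in Sections~\ref{sec:excess} and~\ref{sec:decay}. We rely on the recent classification of minimal surfaces of density two by \textsc{Bi} \cite{Bi}, but not on \cite{HH}.

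\begin{remark}
By Lemma~\ref{lem:volume}, $\Theta(\sigma+)=\pi/2$ whenever $v\geq5/8$. In that range $\beta_g(\sigma)=8\pi-4\pi\log2/g+o(1/g)$, in agreement with \cite{HH}. We expect Theorem~\ref{thm:canham}(ii) to hold for all $v<5/8$. This amounts to an inequality between two explicit integrals over Scherk surfaces, which we prove only for small $v$.
\end{remark}

\section{Scherk surfaces and comparison surfaces}

In this section we construct surfaces which realise equality in \eqref{eq:main}, and we study the reduced volume on $\cK_\theta$. Put $a=\sin(\theta/2)$ and $c=\cos(\theta/2)$. The Scherk surfaces of angle $\theta$ are the similar copies of
\begin{equation}\label{eq:scherk}
 c^2\cosh(x_1/c)-a^2\cosh(x_3/a)=\cos x_2 .
\end{equation}
The four wings approach half-planes parallel to $\{cx_3=\pm ax_1\}$ exponentially fast. Each period has $\int|A|^2=8\pi$ and Euler characteristic $-2$. Let $n_2$ be the component of the unit normal $n$ along the axis. We call $\int n_2^2\dd\mu$ per unit length the \emph{tension}.

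\begin{lemma}\label{lem:tension}
A Scherk surface of angle $\theta$ and period $\ell$ has tension $\ell\Ent(\theta)/\pi$.
\end{lemma}

\begin{proof}
Cut the wings of \eqref{eq:scherk} at $c|x_1|+a|x_3|=R$ and let $R\to\infty$. Let $S$ be the remaining area per unit length and $\tau$ the tension. The field $(x_1,0,x_3)$ has tangential divergence $1+n_2^2$, so $S+\tau=4R+o(1)$. As $x_2$ is harmonic, $S-\tau$ is, up to $o(1)$, the length of the section by the symmetry plane $\{x_2=0\}$. This section consists of four congruent arcs. If such an arc ends at $x_3=2a\eta$, its length is $2\operatorname{arsinh}(a\sinh\eta)=2\eta+2\log a+o(1)$, while $R=2\eta+2c^2\log(a/c)+o(1)$. Hence $\tau=2\Ent(\theta)$.
\end{proof}

The inversion at the origin of a surface $M=\partial\Omega$ with $0\notin\overline\Omega$ has area and volume
\begin{equation}\label{eq:AV}
 \int_M|x|^{-4}\dd\mu,\qquad\int_\Omega|x|^{-6}\dd x .
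\end{equation}
Both are continuous under varifold convergence with multiplicity one, provided the surfaces have uniform quadratic area growth and stay away from the origin.

\begin{lemma}\label{lem:comparison}
For $\theta\in(0,\pi/2]$ and large $g$, there are embedded surfaces of genus $g$ with $\W=8\pi-4\pi\Ent(\theta)/(g+1)+O(g^{-3})$. Every member of $\cK_\theta$ is a limit of M\"obius images of these surfaces, with convergence of area and volume.
\end{lemma}

\begin{proof}
We bend a Scherk surface along a circle, as in the constructions of \textsc{Kapouleas} \cite{Ka}. The complement of a circle in $\mathbb S^3$ is conformal to $\mathbb H^2\times\R/2\pi\mathbb Z$. Use Klein coordinates $(x_1,x_3)$ on $\mathbb H^2$ and put $\varrho=|(x_1,x_3)|$. Planes parallel to the $x_2$-axis are minimal in this metric and correspond to round spheres.

Scale \eqref{eq:scherk} to the period $\ell=2\pi/(g+1)$, and join each wing to its asymptotic half-plane in $\{1/4<\varrho<1/2\}$. The closure in $\mathbb S^3$ is a smooth embedded surface of genus $g$. The four ends are flat cylinders, and the ambient sectional curvature of a tangent plane is $-n_2^2$. Conformal invariance of $\int|A^\circ|^2$ and the Gau\ss--Bonnet theorem therefore give
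\[
 \W=8\pi+\int\bigl(\tfrac14H^2-n_2^2\bigr)\dd\mu
\]
in the product metric. That metric is Euclidean up to $O(\varrho^2)$, whence $|H|\leq C\ell e^{-\varrho/(C\ell)}$. By Lemma~\ref{lem:tension}, $\W=8\pi-2\ell\Ent(\theta)+O(\ell^3)$. The surfaces converge to two spheres of angle $\theta$, and at scale $\ell$ to the Scherk surface. The last assertion follows from \eqref{eq:AV}.
\end{proof}

\begin{lemma}\label{lem:volume}
Two spheres in $\cK_\theta$ have $v\geq(3a-a^3)/(2\sqrt2)$. Equality holds exactly when they are similar to two unit spheres whose centres have distance $2a$. There is $v_0>0$ such that every inverted Scherk surface with $v\leq v_0$ satisfies the strict inequality.
\end{lemma}

\begin{proof}
Let $p,q$ be the sum and the difference of the radii, normalised by $p^2+q^2=4$, so that the area is $8\pi$. The distance $d$ of the centres satisfies $d^2=a^2p^2+c^2q^2$ or $d^2=c^2p^2+a^2q^2$, so $2a\leq d\leq2$. The symmetric difference of the balls has volume $\pi(2d-d^3/6+p^2q^2/(2d))$. As $2d-d^3/6$ increases on $[0,2]$, the first two statements follow.

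Suppose the last one fails. Then there are dilations of \eqref{eq:scherk} by factors $\ell$, and centres of inversion at distance $1$ from them, for which the volume $V$ in \eqref{eq:AV} tends to $0$ and $V\leq Ca$. Near the centres the surfaces converge to a double plane, so $a\to0$ and $\ell a\to0$. Write them as $x_3=\pm u(x_1,x_2)$, with $u=0$ over the holes. By \eqref{eq:scherk}, for every $K$ we have $u\geq K\ell a$ outside discs of radius $C_K\ell a$ around the holes. Thus $V\leq Ca$ forces $\ell\to0$.

Put $b=2\ell a\log(1/a)$. Taking logarithms in \eqref{eq:scherk}, we see that the mean of $\bigl|u-a|x_1|/c-b\bigr|$ over any square of side $2\pi\ell$ is $O(\ell a)=o(b)$. With $Y=\cosh(u/(\ell a))$, differentiation gives
\begin{equation}\label{eq:n3}
 |n_3|=\frac{c\sqrt{Y^2-1}}{Y+\cos(x_2/\ell)}.
\end{equation}
So the area element of each sheet differs from $\mathrm dx_1\mathrm dx_2/c$ by a measure of mass $O(\ell^2a^2\log(1/a))$ per period, which is $o(b)$ per unit length. Let $S$ be the area in \eqref{eq:AV}, and let $S_0,V_0$ belong to the planes $\{cx_3=\pm ax_1\}$ with the same centre. We obtain $V\geq V_0+b/C$ and $|S-S_0|\leq Cb$. Since $V_0\to0$ and $S_0\geq1/C$, this gives $V/S^{3/2}>V_0/S_0^{3/2}$. By the first statement, the strict inequality holds after all.
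\end{proof}

\section{The density deficit}

This section introduces the quantities to be estimated and collects the basic tools. We call a closed connected embedded surface $\Sigma\subset\R^3\cup\{\infty\}$ \emph{admissible} if $0\in\Sigma$ and $\delta:=8\pi-\W(\Sigma)>0$. Here $\W$ is evaluated on a M\"obius image contained in $\R^3$. Our sign convention is $H=\Div_\Sigma n$. We omit the index of a sequence and pass to subsequences freely. Put $n_r=x\cdot n/|x|$ and
\[
 Q(r)=\frac14\int_{B_r}H^2\dd\mu,\qquad
 D(r)=\delta+\frac14\int_{|x|>r}\Bigl(H-\frac{4n_r}{|x|}\Bigr)^2\dd\mu,
\]
\[
 J(r)=\frac1r\int_{\Sigma\cap\partial B_r}\sqrt{1-n_r^2},\qquad
 T(r)=\sup_{s>0}\,\min\Bigl\{\frac sr,\frac rs\Bigr\}^{7/4}(D+Q)(s).
\]
A tilde refers to the image under $x\mapsto x/|x|^2$. Then $\tilde Q(1/r)=D(r)-\delta$ and $\tilde D(1/r)=Q(r)+\delta$. The first variation with the fields $x/|x|^2$ and $x$ gives the monotonicity formula of \cite{Si} in the form
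\begin{equation}\label{eq:mono}
 D+Q=8\pi-2J,\qquad
 \Bigl|\frac{4\mu(B_r)}{r^2}-8\pi+D(r)\Bigr|\leq C\sqrt{Q(r)}.
\end{equation}
(If $\infty\in\Sigma$, approximate by M\"obius images.) So $D$ measures how far the density ratio lies below two. Directly from the definitions,
\begin{equation}\label{eq:radial}
 \int_{B_R\setminus B_r}\frac{n_r^2}{|x|^2}\dd\mu\leq D(r)-D(R)+Q(R)-Q(r).
\end{equation}

\begin{lemma}\label{lem:models}
A sequence of admissible surfaces with $Q(R)\to0$ for every $R$ subconverges, as varifolds and locally in Hausdorff distance, to a plane, a sum of two planes, a catenoid or a Scherk surface.
\end{lemma}

\begin{proof}
The limit is a stationary integral varifold with density ratios at most $2$. It is a cycle modulo $2$ by \cite{Wh}. As in \cite{KLS}, a cone of this kind is a plane or a sum of two planes. Indeed, its link is a geodesic net with even valences, and at a point of valence four the cone splits off a line. If the limit has a point of density $2$, it is such a cone. Otherwise it is smooth and embedded by Allard's theorem. It is then one plane, two planes, or connected with density $2$ at infinity. By \cite[Theorem~1.1]{Bi}, a connected properly embedded minimal surface in $\R^3$ with density $2$ at infinity is a catenoid or a singly periodic Scherk surface.
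\end{proof}

We use the following theorem of \textsc{Bi-Zhou} \cite{BZ}.

\begin{lemma}\label{lem:BZ}
For $\eta>0$ there is $\varepsilon>0$ with the following property. Let $M\ni0$ be a surface properly embedded in $B_1$, with area at most $(1+\varepsilon)\pi$ and $\int H^2\leq\varepsilon$. Then there is a conformal $(1+\eta)$-bi-Lipschitz map of the unit disc into $M$ which covers $M\cap B_{1-\eta}$.
\end{lemma}

Hence the Sobolev--Poincar\'e inequalities hold on $M$. The Laplacian of the parametrisation is bounded by $C|H|$, so $\int_{B_{1/2}}|A|^2\leq1$ for small $\varepsilon$. For the same reason, the measures $|A|^2\mu$ converge in Lemma~\ref{lem:models} wherever the limit is smooth with multiplicity one. The next lemma adapts a device of \textsc{M\"uller-\v Sver\'ak} \cite{MSv}.

\begin{lemma}\label{lem:cacc}
If $\int_{B_r(x)}|A|^2\leq2$, then for every unit vector $\mathbf e$,
\[
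 \int_{B_{r/2}(x)}|A|^2\dd\mu\leq C\int_{B_r(x)}\bigl(H^2+r^{-2}(n\cdot\mathbf e)^2\bigr)\dd\mu .
\]
\end{lemma}

\begin{proof}
Let $\chi$ be a cut-off function. The Gau\ss\ image of its support has area at most $1$. Choose a smooth function $0\leq b\leq4$ on $\mathbb S^2$ which vanishes on this image, is supported in the caps $\{\pm n\cdot\mathbf e>1/2\}$, and has integral $2\pi$ over each cap. As $1-b$ has mean zero on both hemispheres, there is a one-form $\lambda$ with $\mathrm d\lambda=(1-b)\vol_{\mathbb S^2}$ and $|\lambda|\leq C|n\cdot\mathbf e|$. The Gau\ss\ curvature satisfies $K\dd\mu=\mathrm d(n^*\lambda)$ on the support of $\chi$. Hence $|\int\chi^2K|\leq C\int\chi|\nabla\chi||n\cdot\mathbf e||A|$, and $|A|^2=H^2-2K$ gives the claim.
\end{proof}

A \emph{pair} $\cP$ is a sum of two planes through the origin. After a rotation they are $P_\pm=\{x_3=\pm\kappa x_1\}$, with \emph{slope} $\kappa=\tan(\theta/2)\in[0,1]$. Let $G$ be the distance from $n$ to the set of unit normals of $P_\pm$. Following the two-sided excesses of \textsc{Simon} \cite{Si2} and \textsc{Wickramasekera} \cite{Wi}, put
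\[
 Z(\cP,r)=r^{-2}\int_{B_{8r}}(G^2+n_r^2)\dd\mu+r^{-4}\int_{\cP\cap B_{8r}}\dist(\cdot,\Sigma)^2 .
\]
Let $Z(r)$ be the minimum over all pairs, and $\kappa(r)$ the slope of a minimising pair. We write $\DD_r$ for discs in the $(x_1,x_2)$-plane, and $\Sigma|U$ for the part of $\Sigma\cap B_8$ lying over a set $U$. We need a version of Almgren's Lipschitz approximation.

\begin{lemma}\label{lem:graph}
There is $\lambda_0>0$ such that the following holds when $T(1)$ and $Z=Z(\cP,1)$ are small. There are $C$-Lipschitz functions $u_+\geq u_-$ on $\DD_5$ and a set $\cB$ such that $\Sigma|(\DD_5\setminus\cB)$ is the disjoint union of their graphs over $\DD_5\setminus\cB$. If $U\subset\DD_5$ and $U'$ is its $C\sqrt Z$-neighbourhood, then
\begin{equation}\label{eq:bad}
 |\cB\cap U|+\mu\bigl(\Sigma|(\cB\cap U)\bigr)\leq C\mu\bigl(\{G>\lambda_0\}\cap\Sigma|U'\bigr)\leq CZ .
\end{equation}
The functions $\xi_\pm=u_\pm\mp\kappa|x_1|$ and $m=(u_++u_-)/2$ satisfy
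\begin{equation}\label{eq:height}
 \int_{\DD_5}\xi_\pm^2+\int_{\DD_4}|\nabla m|^2\leq CZ .
\end{equation}
\end{lemma}

\begin{proof}
Call $\DD_\rho(y)$ flat if, at scale $\rho$, the surface over it is $\frac1{100}$-close in the Hausdorff and varifold senses to a sum of two planes, each parallel to $P_+$ or $P_-$. Discs of a fixed radius are flat by Lemma~\ref{lem:models}. Suppose that $\DD_\rho(y)$ is flat and
\begin{equation}\label{eq:stop}
 \mu\bigl(\{G>\lambda_0\}\cap\Sigma|\DD_\rho(y)\bigr)\leq\lambda_0\rho^2 .
\end{equation}
Then $\DD_{\rho/2}(y)$ is flat, and the planes move by at most $C\rho$. Indeed, as $\lambda_0$ and $T(1)$ tend to zero, every limit given by Lemma~\ref{lem:models} has $G=0$ over the disc. There it consists of planes parallel to $P_\pm$, whose number is fixed by the projected area.

Let $\cB$ be the set of $y$ for which \eqref{eq:stop} fails for some dyadic $\rho$. Over $y\notin\cB$ there are then exactly two points, and their ordered heights are Lipschitz in $y$. Extend these heights to $\DD_5$. For $y\in\cB$, the largest radius violating \eqref{eq:stop} is at most $C\sqrt Z$, and all larger dyadic discs are flat. Vitali's lemma gives \eqref{eq:bad}. By the lower density bound, $\Sigma|\DD_5$ lies within $C\sqrt Z$ of the graphs.

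We have $\dist(x,\cP)\leq|x|(|n_r|+G)$ on $\Sigma$. Together with the last term of $Z$, this bounds the Hausdorff distance between $\{u_+,u_-\}$ and $\{\pm\kappa x_1\}$ in $L^2$, and hence bounds $\xi_\pm$. Finally let $F(p)=p/\sqrt{1+|p|^2}$. Vertical variations give
\begin{equation}\label{eq:vertical}
 \int\bigl(F(\nabla u_+)+F(\nabla u_-)\bigr)\cdot\nabla\psi=\int Hn_3\psi\dd\mu+O\bigl(\mu\{G>\lambda_0\}\,\|\nabla\psi\|_\infty\bigr).
\end{equation}
As $F$ is odd, the bracket equals $\mathsf M\nabla m$ with $\mathsf M$ bounded and uniformly elliptic. Taking $\psi=\chi^2m$ completes the proof.
\end{proof}

By \eqref{eq:height}, two pairs with $Z(\cdot,1)\leq e$ are within distance $C\sqrt e$ of each other, provided $T(1)\leq Ce$. Summing over dyadic scales, we find that if $Z(\cP,1)\leq e$ and $(Z+T)(r)\leq Cer^{-7/4}$ for $r\leq1$, then
\begin{equation}\label{eq:morrey}
 \int_{B_d}(G^2+n_r^2)\dd\mu\leq Ce\,d^{1/4}\qquad(0<d\leq1).
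\end{equation}

Put $x^\perp=(x_1,0,x_3)$, $\varrho=|x^\perp|$ and $z=x^\perp\cdot n$, so that $|x|n_r=z+x_2n_2$. Fix a smooth non-increasing function $\phi\geq0$ which equals $1$ near $0$ and is positive exactly on $[0,1)$. With $r=|x|$, define
\[
 \beta(r)=\int_{1/2}^1\phi(\lambda r)\dd\lambda,\qquad
 \cQ=\beta\,(n_2^2-n_r^2)-\beta'n_rz+\frac{\beta'}{2r}(\varrho^2n_2^2+z^2).
\]
The point of the next lemma is that $\cQ$ vanishes on the axis when $z=0$.

\begin{lemma}\label{lem:axis}
In the situation of Lemma~\ref{lem:graph},
\begin{equation}\label{eq:axis}
 \int_0^2\beta r\,(4\pi-J)\dd r\leq\int\bigl(2\beta n_r^2+\cQ-\beta Hz\bigr)\dd\mu+C\mathcal R,
\end{equation}
where $\mathcal R=\sum_\pm\bigl(\int_{-2}^2|u_\pm(0,x_2)|^3\dd x_2+\int_{\cB\cap\DD_2}(x_1^2+u_\pm^2)\bigr)$. In particular,
\begin{equation}\label{eq:crude}
 D(1)+Q(1)\leq CZ+C\sqrt{Q(2)Z}.
\end{equation}
\end{lemma}

\begin{proof}
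Put $\omega=-\beta'\varrho^2/r\geq0$. The first variation with the field $\beta x^\perp$ reads
\[
 \int\beta\dd\mu=\int\bigl(\omega-\beta n_2^2+\beta'n_rz+\beta Hz\bigr)\dd\mu .
\]
The map $(\varrho,x_2)$ from $\Sigma$ to the half-plane has Jacobian
\[
 (1-n_2^2-z^2/\varrho^2)^{1/2}\leq1-\tfrac12(n_2^2+z^2/\varrho^2).
\]
Each of the two graphs covers at least twice the points with $\varrho>|u_\pm(0,x_2)|$. The integral of $\omega$ over the half-plane is $\pi\int\beta r\dd r$. Hence
\[
 \int\omega\dd\mu\geq4\pi\int\beta r\dd r+\frac12\int\omega\,(n_2^2+z^2/\varrho^2)\dd\mu-C\mathcal R .
\]
The coarea formula $\int\beta rJ\dd r=\int\beta(1-n_r^2)\dd\mu$ now gives \eqref{eq:axis}. Since $\xi_\pm$ is Lipschitz, \eqref{eq:height} implies
\begin{equation}\label{eq:cube}
 |\xi_\pm|\leq CZ^{1/4},\qquad\int_{-2}^2|u_\pm(0,x_2)|^3\dd x_2\leq C\int_{\DD_3\cap\{|x_1|<Z^{1/4}\}}\xi_\pm^2 .
\end{equation}
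So $\mathcal R\leq CZ$, and \eqref{eq:crude} follows from \eqref{eq:mono} and $|n_2|\leq G$.
\end{proof}

\begin{remark}\label{rem:linear}
Let $w$ be a smooth function on a plane $P$ containing the axis, with $w(0)=0$. On the normal graph of $tw$, the coefficients of $t$ in $n_2$, $z$, $n_r$ and $H$ are
\begin{equation}\label{eq:linear}
 -\partial_2w,\qquad w-\varrho\,\partial_\varrho w,\qquad(w-x\cdot\nabla w)/r,\qquad-\Delta w .
\end{equation}
In polar coordinates $(r,\alpha)$, with $\hat w=w/r$, the coefficient of $t^2$ in $2\pi-J$ is
\[
 y[w](r)=\frac12\int_0^{2\pi}\bigl((r\partial_r\hat w)^2+\hat w^2-(\partial_\alpha\hat w)^2\bigr)\dd\alpha .
\]
For this single graph the preceding proof loses only $o(t^2)$. Thus
\begin{equation}\label{eq:linaxis}
 \int\beta r\,y[w]\dd r=\int_P\bigl(2\beta n_r^2+\cQ-\beta Hz\bigr)
\end{equation}
with \eqref{eq:linear} inserted. This extends to $w\in W^{2,2}$ with $w(0)=0$. If $w$ is harmonic, then $\hat w$ has mean zero on circles, so $y[w]\leq\frac12\int n_r^2\dd\alpha$ and $\int_P\cQ\leq0$.
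\end{remark}

\section{Control of the excess}\label{sec:excess}

In this section we show that $D$ and $Q$ control the distance to a pair, with a constant independent of its slope.

\begin{lemma}\label{lem:blowup}
Consider admissible surfaces and numbers $e\to0$ with
\[
 (Z+D+Q)(r)\leq Ce\max\{r,1/r\}^{7/4},\qquad Q(R)-Q(1/R)=o(e)
\]
for all $r$ and every fixed $R$.
\begin{enumerate}
\item[(a)] If $D(1/R)-D(R)=o(e)$ for every $R$, then $(Z+D+Q)(1)=o(e)$.
\item[(b)] If $\kappa(1)^2=O(e)$, then $\limsup(D+Q)(r)/e$ is bounded independently of $r\in(0,1]$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work in $B_8$ with a minimising pair. By \eqref{eq:morrey}, $\|H\|_{L^{3/2}}=o(\sqrt e)$ and $\int|H|G=o(e)$. In case (a), \eqref{eq:radial} and \eqref{eq:morrey} also give $\int n_r^2=o(e)$.

\emph{Step 1: over $\DD_{11/2}$, $\mu\{G>\lambda\}=o(e)$ for every $\lambda>0$.}
Fix $\eta\ll\lambda^2$. For $x$ with $G(x)>\lambda$, let $\rho$ be the largest radius below $1/10$ with $\int_{B_\rho(x)}G^2=\eta\rho^2$. These radii tend to zero. Choose disjoint balls of this kind whose fivefold enlargements cover the set in question. Then $\sum\rho^2\leq Ce/\eta$. Any limit $M$ of the surfaces $(\Sigma-x)/\rho$ is as in Lemma~\ref{lem:models} and has $\int_{B_s}G^2\leq\eta s^2$ for $s\geq1$. If $M$ consists of planes, then $G<\lambda$ on $M$, and the enlarged ball contributes $o(\rho^2)$.

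Suppose $M$ is not flat. It is neither a cone nor a cylinder, so $\int_{B_\rho(x)}n_r^2$ is at least a positive multiple of $\rho^2$. By compactness, for every $\eta'>0$ each ball therefore contributes at most $\eta'\rho^2+C_{\eta'}\int_{B_\rho(x)}n_r^2$, far enough along the sequence. This settles case (a).

In case (b), $G$ is the tilt from the horizontal in the limit. So a non-flat $M$ is a catenoid or a Scherk surface whose ends have slope $O(\sqrt\eta)$. By \eqref{eq:scherk} and \eqref{eq:n3}, the set $\{G\geq\lambda\}$ lies within $C_\lambda b$ of the necks, where $b$ is their radius. If it meets $\overline{B_5}$, then $b\leq C_\lambda\sqrt\eta$. As $\eta\to0$, the necks separate at scale $b$ and converge to a catenoid, on which $\int G^2=\infty$. Hence the area of $\{G\geq\lambda\}\cap\overline{B_5}$ is $o_\eta(1)\int_{B_6}G^2=o_\eta(1)\,\eta$. We sum over the balls and let $\eta\to0$.

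\emph{Step 2: the linearised equations.}
By \eqref{eq:bad}, the errors coming from $\cB$ are $o(e)$. The matrix $\mathsf M$ in \eqref{eq:vertical} converges in measure to a multiple of $\operatorname{diag}(c^2,1)$, where $c^2=\lim1/(1+\kappa^2)$. So $m/\sqrt e$ converges weakly to a solution $m_\infty$ of $(c^2\partial_1^2+\partial_2^2)m_\infty=0$. Testing with $\chi^2(m-\sqrt e\,m_\infty)$ shows that the convergence is strong in $W^{1,2}_{\rm loc}$.

Identify $\R^2$ with $\mathbb C$ and put $\zeta(p)=p^2/\sqrt{1+|p|^2}$, $\zeta_\pm=\zeta(\nabla u_\pm)$ and $\zeta_0=\zeta(\kappa)$. The horizontal first variation of a graph with gradient $p$ is given by the tensor
\begin{equation}\label{eq:stress}
 S(p)=\sqrt{1+|p|^2}\,\mathrm{Id}-\frac{p\otimes p}{\sqrt{1+|p|^2}},\qquad
 \Div S=\bar\partial\sqrt{4+|\zeta|^2}-\partial\zeta .
\end{equation}
Let $h^2=\kappa^2+e$. Call a function \emph{negligible} if it is the sum of a term $o(h\sqrt e)$ in $L^2$ and a term $o(e)$ in $L^1$. Off $\cB$ we have $|\zeta_\pm-\zeta_0|\leq C(\kappa G+G^2)$, so $|\zeta_\pm-\zeta_0|^2$ is negligible by Step~1. Therefore $\Psi=\zeta_++\zeta_--2\zeta_0$ satisfies the elliptic system
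\[
 \partial\Psi-k\,\bar\partial\re\Psi=f+\Div R,\qquad k=\zeta_0(4+\zeta_0^2)^{-1/2}\leq1/3 .
\]
Here $R$ is negligible up to a measure of mass $o(e)$, and $f$ is the projection of a measure bounded by $C|H|(\kappa+G)\mu$. Convolution of $f$ with the fundamental solution gives a negligible function. To the part of $R$ of mass $o(e)$ we apply the Calder\'on--Zygmund decomposition at height $h^2$. On $\DD_3$ we obtain
\begin{equation}\label{eq:CZ}
 \Psi=\Psi_0+\Psi_1+\text{negligible}.
\end{equation}
The function $\Psi_0$ solves the homogeneous system and is $O(h\sqrt e)$ with all derivatives. The function $\Psi_1$ is the singular integral of the bad part. So there is a set $E$ with
\[
 |E|=o(e/h^2),\qquad\int_{\DD_3\setminus E}|\Psi_1|=o(e),\qquad\int\psi\,\Psi_1=o(e)\quad\text{for }\psi\in C_c^\infty(\DD_3).
\]

\emph{Step 3: proof of (b).}
By Step~2, $|\nabla u_\pm|\leq C\sqrt e$ outside a set of measure $o(1)$. So the limits $U_\pm$ of $u_\pm/\sqrt e$ are Lipschitz. The bound on $n_r$ gives $(U_\pm-x\cdot\nabla U_\pm)/|x|\in L^2$, whence $U_\pm(0)=0$ and $|U_\pm|\leq C|x|$. The first variation with $\chi^2x_3\mathbf e_3$ yields $\limsup e^{-1}\int_{B_r}(1-n_3^2)\leq Cr^2$. Comparing with the double horizontal plane, and using \eqref{eq:morrey} near the origin, we get $\limsup Z(r)/e\leq C$. Now apply \eqref{eq:crude} at scale $r$.

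\emph{Step 4: proof of (a).}
Now $u_\pm=x\cdot\nabla u_\pm+o(\sqrt e)$ in $L^2$, so $m_\infty$ is linear. We first show that $\Psi_1$ is negligible. By \eqref{eq:height}, $\kappa^2|\{|u_\pm|>10\kappa\}|\leq Ce$. Hence $(|u_\pm|-10\kappa)_+$ is $O(\sqrt e)$ in $W^{1,2}$, and $\int_Eu_\pm^2=o(e)$. Let $\chi\geq0$ be a cut-off function vanishing near $0$. Testing $\Psi_1$ with $\chi\,\bar x^2/|x|^2$ and using \eqref{eq:CZ} gives
\[
 \sum_\pm\int_E\chi\,\frac{2(\partial_ru_\pm)^2-|\nabla u_\pm|^2}{\sqrt{1+|\nabla u_\pm|^2}}=o(e).
\]
The radial derivatives contribute $o(e)$. With \eqref{eq:morrey}, it follows that $\int_E|\nabla u_\pm|^2=o(e)$ locally in $\DD_3$, as required.

Put $u=(u_+-u_-)/2\geq0$. As $\zeta$ is even and $\nabla m/\sqrt e$ converges in $L^2$ to a constant, $\zeta_++\zeta_--2\zeta(\nabla u)$ is a constant $O(e)$ up to $o(e)$ in $L^1$. So $\zeta(\nabla u)=\zeta_1+\text{negligible}$, where $\zeta_1-\zeta_0$ has the properties of $\Psi_0$. Moreover, on annuli $u/|x|$ is within $o(\sqrt e)$ in $L^2$ of a function of the angle alone.

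If $e=o(\kappa^2)$, write $\zeta_1=\zeta(\kappa+\sqrt e\,q)$. By \eqref{eq:stress}, $q$ converges to the gradient of a solution of $(c^2\partial_1^2+\partial_2^2)V=0$. In $L^2$ we have $\nabla u=\pm(\kappa+\sqrt e\,q)+o(\sqrt e)$, with a sign depending on the point. Hence $u=|\kappa x_1+\sqrt e\,x\cdot q|+o(\sqrt e)$. So $x\cdot\nabla V$ is homogeneous of degree one, and $\nabla V$ is constant.

If $\kappa^2=O(e)$, then $(\nabla u)^2/e$ converges in $L^1$ to an antiholomorphic function $\Phi$, and $(\re(\bar x\sqrt\Phi))^2/|x|^2$ does not depend on the radius. If $\Phi(0)\neq0$, then $\bar x(\sqrt\Phi-\sqrt{\Phi(0)})$ is imaginary near $0$. If $\Phi(0)=0$, then $\bar x^2\Phi$ is real. Either way $\Phi$ is constant.

In both cases there are constant vectors $p$ with $\nabla u=\pm p+o(\sqrt e)$ and $u=|x\cdot p|+o(\sqrt e)$. The planes $x_3=\sqrt e\,m_\infty\pm x\cdot p$ show that $Z(1/4)=o(e)$. The hypotheses are invariant under a fixed dilation, so $Z(1)=o(e)$, and \eqref{eq:crude} completes the proof.
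\end{proof}

\begin{corollary}\label{cor:excess}
\begin{enumerate}
\item[(a)] There is a universal constant $C$ such that $Z(r)\leq CT(r)$ for all admissible surfaces and all $r$.
\item[(b)] Suppose that $e\to0$, that $D+Q\leq Ce\max\{r,1/r\}^{3/2}$, and that $\limsup(D+Q)(r)/e$ is bounded independently of $r\in(0,1]$. Then $D(1)=o(e)$.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) We always have $Z\leq C$ and $T\geq\delta$. Suppose that $\sup Z/T\to\infty$ along a sequence. Scale a radius at which half of the supremum is reached to $1$, and put $e=Z(1)$. Then $T(1)=o(e)$, so the surfaces converge to a pair and $e\to0$. Lemma~\ref{lem:blowup}(a) gives $Z(1)=o(e)$, which is absurd.

(b) The functions $D/e$ and $Q/e$ subconverge to bounded monotone functions on $(0,1]$. Let $r\to0$ sufficiently slowly along the sequence. Then $D$ and $Q$ vary by $o(e)$ on $[r/R,Rr]$ for every $R$, and $T(r)\leq Ce$ because $3/2<7/4$. By Lemma~\ref{lem:blowup}(a), $D(1)\leq D(r)=o(e)$.
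\end{proof}

\section{Decay of the density deficit}\label{sec:decay}

On a Scherk surface of tension $\tau$, the function $z$ is bounded and
\begin{equation}\label{eq:scherkD}
 r\int_{|x|>r}\frac{4n_r^2}{|x|^2}\dd\mu\to8\tau\qquad\text{as }r\to\infty .
\end{equation}
In this section we show that $D$ decays at least at this rate, up to errors controlled by $Q$. The first step is to match opposite wings across the axis. The letter $\gamma$ denotes small positive universal exponents.

\begin{lemma}\label{lem:wings}
Let $T(1)+Z(\cP,1)\leq e$. Suppose that $N=e/\kappa^2$ is sufficiently small and that $N^{1/10}\log(1/e)\leq1$. Then over $\DD_4\cap\{|x_1|>N^{2/5}\}$ the surface consists of four wings, one in each quadrant of the $(x_1,x_3)$-plane. Orient them upwards, and let $\nu$ be the upward normal of $\cP$ in the same quadrant. Over $\DD_3$, for $N^{1/5}\leq d\leq1$,
\begin{gather}
 \int_{|x_1|<d}z^2\dd\mu+\int_{|x_1|<d}\xi_\pm^2\leq Cde,\label{eq:near}\\
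 \int_{|x_1|>d}|n-\nu|^4\dd\mu+|\cB\cap\{|x_1|>d\}|\leq Ce^2/d^2.\label{eq:far}
\end{gather}
Moreover, there are smooth functions $w_\pm$ on the parts of $P_\pm$ over $\DD_3$ with
\[
 \|w_\pm\|_{L^2}^2\leq Ce,\qquad\|\Delta w_\pm\|_{L^2}^2\leq C\bigl(Q(8)+N^\gamma e\bigr)
\]
and the following property. On the wings over $\{|x_1|>N^\gamma\}$, the functions $x\cdot\nu$, $n_2$ and $z$ differ from $w_\pm$, $-\partial_2w_\pm$ and $w_\pm-\varrho\,\partial_\varrho w_\pm$, composed with the vertical projection, by at most $C\sqrt{N^\gamma e}$ in $L^2$.
\end{lemma}

\begin{proof}
We shrink the disc slightly in each step.

\emph{Step 1: separation.}
Write $\nabla u_+=\pm(\kappa\mathbf e_1+q_+)$ with $\|q_+\|_{L^2}^2\leq Ce$, the sign depending on the point, and define $q_-$ likewise. In every direction pointing away from the axis, the derivative of $\xi_+$ is at most $|q_+|$. Integrate along these rays up to lengths between $1/2$ and $1$, and average. Using the Lipschitz bound up to length $\sqrt e$, we find $\xi_+\geq-C\sqrt{e\log(1/e)}$. The same bound holds for $-\xi_-$. It is small compared with $\kappa N^{2/5}$. As $\Sigma$ lies within $C\sqrt e$ of the graphs, it avoids $\{x_3=0\}$ where $|x_1|>N^{2/5}$.

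\emph{Step 2: the wings.}
Consider a ball of radius $\rho=|x_1|/10$ about a point of a wing with $|x_1|>2N^{2/5}$. There the wing differs from one Lipschitz graph by area $Ce\ll\rho^2$, and $\int G^2\ll\rho^2$. By compactness it is close to a plane of multiplicity one. Lemmas~\ref{lem:BZ} and~\ref{lem:cacc} bound $\int|A|^2$ on a smaller ball by $C\int(H^2+\rho^{-2}G^2)$. So the mean of $n$ lies within $C\sqrt e/\rho\ll\kappa$ of a normal of $P_+$ or $P_-$. This normal is the same for overlapping balls, and it equals $\nu$ by \eqref{eq:height}. Summing the Sobolev--Poincar\'e inequalities over such balls and using \eqref{eq:bad}, we obtain \eqref{eq:far} and
\[
 \int_{|x_1|>2N^{2/5}}|\nabla\xi_\pm|^2\leq Ce,\qquad\int_{|x_1|>d}|A|^2\dd\mu\leq Ce/d^2 .
\]
In the remaining strip, $|\nabla\xi_\pm|\leq2\kappa+|q_\pm|$. Integration in $x_1$ gives
\[
 \int_{|x_1|<d}\bigl(\xi_\pm^2+x_1^2|\nabla\xi_\pm|^2\bigr)\leq C(de+\kappa^2N^{6/5})\leq Cde .
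\]
Off $\cB$ we have $|z|\leq|\xi_\pm-x_1\partial_1\xi_\pm|$, and over $\cB\cap\{|x_1|<d\}$ we have $|z|\leq Cd$. This proves \eqref{eq:near}.

\emph{Step 3: matching.}
Let $W_\pm$ equal $\xi_\pm$ for $x_1>0$ and $\xi_\mp$ for $x_1<0$. Put $c^2=1/(1+\kappa^2)$, so that $\Delta=c^2\partial_1^2+\partial_2^2$ is the Laplacian of $P_\pm$. With $d=N^{1/5}$, we claim that for all test functions $\psi$,
\begin{equation}\label{eq:weak}
 \Bigl|\int W_\pm\Delta\psi\Bigr|\leq C\sqrt{Q(8)}\,\|\psi\|_{L^2}+C\sqrt{de}\,\|\psi\|_{C^2}.
\end{equation}
For $W_++W_-=2m$ this follows by linearising \eqref{eq:vertical}, the quadratic errors being $O(e)$.

Let $V=W_+-W_-$. On $\{|x_1|>d\}$, Step~2 allows us to choose the signs so that $q_++q_-=\nabla V$. For $p=\pm(\kappa\mathbf e_1+q)$, the tensor \eqref{eq:stress} has
\[
 S_{11}=c-\kappa c^3q_1+O(|q|^2),\qquad S_{12}=-\kappa cq_2+O(|q|^2).
\]
We test the first variation with $\psi\mathbf e_1$ and divide by $\kappa$. Since $|n_1|\leq\kappa+G$ and $e/\kappa\leq\sqrt{de}$, the integral
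\[
 \int_{|x_1|>d}\bigl(c^2\partial_1V\partial_1\psi+\partial_2V\partial_2\psi\bigr)
\]
is bounded by the right side of \eqref{eq:weak}. After integrating by parts and using \eqref{eq:near}, it remains to bound the jump term
\[
 \int\bigl(V(d,x_2)-V(-d,x_2)\bigr)\,\partial_1\psi(0,x_2)\dd x_2 .
\]
Normalise $\|\psi\|_{C^2}=1$. Put $\eta=\chi(x_1/d)\,\partial_1\psi(0,x_2)$, where $\chi=1$ on $[-1,1]$ and $\chi$ is supported in $[-2,2]$. The first variation with $x_3\eta\,\mathbf e_3$ gives
\[
 \sum_\pm\int\bigl(\eta\,\nabla u_\pm+u_\pm\nabla\eta\bigr)\cdot F(\nabla u_\pm)=O(\kappa\sqrt{de}+e).
\]
Up to $O(\kappa\sqrt{de}+e/\sqrt d)$, the left side equals
\[
 \kappa c\int\bigl(2\kappa\eta+2\kappa x_1\partial_1\eta+V\partial_1\eta\bigr)=\kappa c\int V\partial_1\eta .
\]
Hence $\int V\partial_1\eta=O(\sqrt{de})$. By Step~2 this integral is minus the jump term, up to $O(\sqrt{de})$. This proves \eqref{eq:weak}.

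Finally let $w_\pm$ be the mollification of $cW_\pm$ at scale $\lambda=N^{1/100}$. By \eqref{eq:weak}, $\|\Delta w_\pm\|_{L^2}\leq C\sqrt{Q(8)}+C\lambda^{-3}\sqrt{de}$. On $\{|x_1|>\sqrt\lambda\}$, the Poincar\'e inequality for $n$ at scale $\lambda$ and \eqref{eq:far} give $\|w_\pm-cW_\pm\|_{W^{1,2}}^2\leq C\lambda e$. The nonlinear terms in $n_2$ and $z$ are controlled by \eqref{eq:far}.
\end{proof}

Define
\[
 Y(R)=\frac1R\int_0^\infty\phi(r/R)\,rD(r)\dd r,\qquad D^*(R)=\sup_{0<\lambda\leq1}\lambda^{3/2}D(\lambda R).
\]
Then $D^*$ is non-increasing, and $RD(R)\leq CY(R)\leq C'RD^*(R)$.

\begin{lemma}\label{lem:almost}
Under the hypotheses of Lemma~\ref{lem:wings},
\[
 Y(2)\leq Y(1)+Ce\,\varepsilon^\gamma,\qquad\text{where }\varepsilon=N+Q(8)/e .
\]
\end{lemma}

\begin{proof}
The definition of $D$ gives $4\int\beta n_r^2\dd\mu=-\int\beta r^2\dd D+O(e\sqrt\varepsilon)$. Moreover, $\int\beta r\dd(rD)=Y(2)-Y(1)$, because $(\beta r)'=\phi(r)-\frac12\phi(r/2)$. By \eqref{eq:mono} and \eqref{eq:axis}, it suffices to bound $\mathcal R$ and $\int\cQ\dd\mu$ from above by $Ce\,\varepsilon^\gamma$. For $\mathcal R$ this follows from \eqref{eq:cube}, \eqref{eq:near} and \eqref{eq:far}.

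Up to an error $C\sqrt{\varepsilon^\gamma e}$ in $W^{1,2}$, we may assume that $w_\pm$ is harmonic near $\overline{B_2}$. Comparing $n_r$ with its linearisation on $B_{2d}\setminus B_d$ and using \eqref{eq:morrey}, we get $w_\pm(0)^2\leq Ce(d^{1/4}+\varepsilon^\gamma/d^2)$. After decreasing $\gamma$, we may therefore also assume $w_\pm(0)=0$. We have
\[
 |\cQ|\leq C(n_2^2+n_r^2),\qquad|\cQ|\leq Cr^{-2}\bigl(\varrho^2n_2^2+z^2+|zn_2|\bigr).
\]
Let $d$ be a sufficiently small positive power of $\varepsilon$. By \eqref{eq:morrey} and \eqref{eq:near}, the sets $B_d$ and $\{|x_1|<d^{10}\}$ contribute at most $Ced^{1/4}$ to $\int|\cQ|$. The same is true for the linearised expressions. On the remaining set, Lemma~\ref{lem:wings} lets us replace $\Sigma$ by the linearised expressions, with error $Ce\,\varepsilon^\gamma$. Their total integral is non-positive by Remark~\ref{rem:linear}.
\end{proof}

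\begin{lemma}\label{lem:decay}
There are $\varepsilon_0,C>0$ with the following property. If $\Sigma$ is admissible, $Q(r)\leq e(1+r)$ for all $r$, and $D^*(r_0)\leq\varepsilon_0$, then
\[
 D^*(r)\leq C\Bigl(e+\Bigl(\frac{r_0}r\Bigr)^{3/2}+\sqrt{\kappa(r)}\,\frac{r_0}r\Bigr)\qquad\text{for }r_0\leq r\leq1 .
\]
\end{lemma}

\begin{proof}
We may assume $D^*\geq\Lambda e$ on $[r_0,r]$ for a large constant $\Lambda$. There $Z+T\leq CD^*$, so $\kappa$ changes by at most $C\sqrt{D^*(s)}$ between $s$ and $2s$. For $\Lambda$ large and $\varepsilon_0$ small, we have two facts on this interval.

First, there is $K$ such that $D^*(Ks)\leq D^*(s)/2$. Otherwise take a sequence with $K,\Lambda\to\infty$ and $\varepsilon_0\to0$. As $D$ is monotone, there is $s'\in[s,\sqrt Ks]$ such that $D$ varies by $o(D^*(s))$ on $[s'/R,Rs']$ for every $R$. Lemma~\ref{lem:blowup}(a) gives $D(s')=o(D^*(s))$. So $D^*(Ks)=o(D^*(s))$, a contradiction. Consequently, for some $\alpha>0$,
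\begin{equation}\label{eq:power}
 D^*(s')\leq C(s/s')^\alpha D^*(s)\qquad\text{for }r_0\leq s\leq s'\leq r .
\end{equation}

Second, given $c_1>0$, after adjusting $\Lambda$ and $\varepsilon_0$ the inequality $D^*(s)\geq c_1\kappa(s)^2$ implies $D(s)\leq D^*(s)/2$. This follows by contradiction from Lemma~\ref{lem:blowup}(b) and Corollary~\ref{cor:excess}(b).

Fix a small $c_0>0$. Let $r_1$ be the first radius $2^jr_0$ with $D^*(r_1)\leq c_0\kappa(r_1)^2$. By the second fact, $s^{3/2}D^*(s)$ is constant between $r_0$ and $\min\{r,r_1\}$, so $D^*(s)\leq(r_0/s)^{3/2}$ there. This proves the lemma unless $r_1<r$. In that case put $\kappa=\kappa(r_1)$. Then
\[
 r_1D^*(r_1)\leq r_0D^*(r_1)^{1/3}\leq r_0\kappa^{2/3}.
\]
By \eqref{eq:power} and the smallness of $c_0$, the slope stays between $\kappa/2$ and $2\kappa$ on $[r_1,r]$. Between $r_1$ and $r_2=\kappa^{-1/6}r_1$, monotonicity gives $sD^*(s)\leq r_0\sqrt\kappa$.

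For $s\geq r_2$ we have $D^*(s)/\kappa^2\leq Cc_0\kappa^{\alpha/6}$, so Lemma~\ref{lem:almost} applies at scale $s$. It gives
\[
 Y(2s)\leq Y(s)+CsD^*(s)\bigl(D^*(s)/\kappa^2+e/D^*(s)\bigr)^\gamma .
\]
By \eqref{eq:power}, the last factor has bounded sum over the radii $s=2^jr_2\leq r$. Also, $sD^*(s)\leq r_0\sqrt\kappa+C\max_{i\leq j}Y(2^ir_2)$. The discrete Gronwall inequality yields $rD^*(r)\leq Cr_0\sqrt\kappa$.
\end{proof}

\section{Balance of energy and genus}

In this section we prove Theorem~\ref{thm:main} and deduce Theorem~\ref{thm:canham}. Constants may now depend on the sequence.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Step 1: normalisation.}
The conformally invariant measure $|A^\circ|^2\mu$ has mass $8\pi g+O(1)$. By Hersch's balancing argument, we may assume that its centre of mass in $\mathbb S^3$ vanishes. The limit of the normalised measures then has two distinct points $p_1,p_2$ in its support. Let $M$ be the varifold limit of the surfaces. They are connected, so $p_1,p_2$ lie in the support of $M$.

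Suppose $M$ has density less than $2$ at $p_i$. Then its tangent cones there are planes of multiplicity one. By Lemma~\ref{lem:BZ}, the surfaces are single annuli with $\int|A|^2\to0$ in slowly shrinking shells around $p_i$. Using \cite[Lemmas~2.1 and~2.2]{Si}, replace the outer part by a planar end at a cost $o(1)$, and invert. The genus of the resulting closed surfaces tends to infinity. Since $\boldsymbol\beta_g\to8\pi$ by \cite{KLS}, Willmore energy at least $4\pi$ concentrates at $p_i$. By the Li--Yau inequality, $\W(M)$ is at least $4\pi$ times any density of $M$. So the density is less than $2$ at the other point as well, and the total energy is at least $12\pi$. This is impossible.

Thus both densities are at least $2$, $\W(M)=8\pi$, and no Willmore energy concentrates. Send $p_1,p_2$ to $0,\infty$. For $x\in\Sigma\cap B_{1/2}$, let $\rho(x)$ be the radius with $\int_{B_{\rho(x)}(x)}|A|^2=1$. Choose $y_1$ minimising $\rho(x)/(\frac12-|x|)$, and put $L_1=\rho(y_1)$. The minimum tends to zero. Moreover $\rho\geq L_1/2$ on $B_{1/4}$, and eventually on $B_{RL_1}(y_1)$ for each $R$. The limit of $(\Sigma-y_1)/L_1$ does not consist of planes. Indeed, two planes have a common tangent direction, so Lemma~\ref{lem:cacc} would contradict the definition of $L_1$. The limit therefore has density two at infinity. Choose $y_2,L_2$ in the same way on the inverted surface. We may assume $L:=L_1\geq L_2$.

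A convergent sequence of M\"obius maps sends $y_1,y_2$ to $0,\infty$. Afterwards $D^*(\Lambda L)\leq\varepsilon_0$ and $\tilde D^*(\Lambda L)\leq\varepsilon_0$ for some $\Lambda$, and $(D+Q)(r)\to0$ whenever $L\ll r\ll1/L$. So $\Sigma$ converges to a pair, that is, to two great spheres. Let $\theta$ be their angle. Cover the image of $\Sigma\cap B_{1/4}$ by balls of radius $L/C$, and apply Lemma~\ref{lem:cacc} with the radial direction at each centre. For some fixed $R$, this gives
\begin{equation}\label{eq:genus}
 g\leq C\log(1/L)+CL^{-2}\int_{B_R}n_r^2\dd\mu .
\end{equation}

\emph{Step 2: the order of magnitude, and the case $\theta=0$.}
We claim that
\begin{equation}\label{eq:order}
 (D+Q)(r)\leq CL(r+1/r)\qquad\text{for all }r>0 .
\end{equation}
If not, choose radii at which the ratio of the two sides is at least half of its supremum. They satisfy $L\ll r\ll1/L$, so $e=(D+Q)(r)\to0$. Scale them to $1$. Then $D+Q\leq2e\max\{r,1/r\}$, and Lemma~\ref{lem:decay} applies with $r_0=o(e)$. By Corollary~\ref{cor:excess}(b), $D(1)=o(e)$. In the same way $Q(1)\leq\tilde D(1)=o(e)$, a contradiction.

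By \eqref{eq:radial}, \eqref{eq:genus} and \eqref{eq:order}, both $gL$ and $\delta/L$ are bounded. If $\theta=0$, then $\kappa(r)\to0$ for every $r$. Lemma~\ref{lem:decay} and Corollary~\ref{cor:excess}(b), with $e=CL$, then give $\delta\leq D(1)=o(L)$. Whenever $\delta=o(L)$, we have $g\delta\to0$ and there is nothing left to prove. So from now on $\theta>0$ and $\lim\delta/L>0$.

\emph{Step 3: the tension.}
Fix the coordinates by a minimising pair at scale $1$. Lemma~\ref{lem:wings} applies on every ball, with $e=CL$. The functions $w_\pm/\sqrt L$ converge to limits in $W^{2,2}_{\rm loc}(P_\pm)$, again denoted by $w_\pm$. By \eqref{eq:morrey}, $w_\pm(0)=0$. Away from the axis, $n_2/\sqrt L$ and $z/\sqrt L$ converge strongly to the expressions \eqref{eq:linear}, and $H/\sqrt L$ converges weakly to $-\Delta w_\pm$. By \eqref{eq:near}, $z^2\mu/L$ does not concentrate on the axis. Let $\tau$, $j$ and $\mathsf h$ be the parts on the axis of the limits of the measures
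\[
 n_2^2\,\mu/L,\qquad Hn_2\,\mu/L,\qquad H^2\mu/L .
\]

Write $s=x_2$ and consider $X=\chi(\varrho)(\psi(s)\mathbf e_2-\psi'(s)x^\perp)$, where $\chi,\psi$ have compact support and $\chi=1$ near $0$. Then $\Div_\Sigma X$ is the sum of a quadratic form in $(n_2,z)$ and the planar divergence $\omega$ of $X$ in the $(\varrho,s)$-half-plane. Near the axis $\omega=0$, and the form is $-2\psi'n_2^2+\psi''n_2z$. The function $\omega$ has integral zero over the half-plane, and each wing covers its support with degree $\pm1$. By \eqref{eq:far},
\[
 \int\omega\dd\mu=\frac12\int\omega\,(n_2^2+z^2/\varrho^2)\dd\mu+o(L).
\]
We can therefore divide $\int\Div_\Sigma X=\int HX\cdot n$ by $L$ and pass to the limit. The terms off the axis are the coefficients of $t^2$ in the same identity for the graphs of $tw_\pm$, so they cancel. There remains $2\tau'=j$. By the Cauchy--Schwarz inequality, $j$ is absolutely continuous with respect to $\tau$, and $\mathsf h\geq(\mathrm dj/\mathrm d\tau)^2\tau$. So $\tau$ is a continuous function, $\sqrt\tau\in W^{1,2}_{\rm loc}$, and
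\begin{equation}\label{eq:kinetic}
 \liminf\frac{Q(r)}L\geq4\int_{-r}^r\bigl((\sqrt\tau)'\bigr)^2\dd s+\frac14\sum_\pm\int_{P_\pm\cap B_r}(\Delta w_\pm)^2 .
\end{equation}

The same holds for the inverted surface. By \eqref{eq:height} we may use the same pair, and then $\tilde w_\pm(x)=|x|^2w_\pm(x/|x|^2)$. The measure $n_r^2|x|^{-2}\mu$ is invariant under the inversion, so $\tilde\tau(1/s)=\tau(s)/s^2$. Therefore
\[
 U(\varphi)=\Bigl(\frac{2\tau(s)}{1+s^2}\Bigr)^{1/2},\qquad s=\tan\frac\varphi2,
\]
belongs to $W^{1,2}(\R/2\pi\mathbb Z)$.

\emph{Step 4: the energy.}
By \eqref{eq:mono}, $\delta=2(4\pi-J(r))-Q(r)-\tilde Q(1/r)$. We multiply by $\beta r/L$ and integrate. In \eqref{eq:axis} we have $\mathcal R=o(L)$, and only the term $2\beta n_r^2$ concentrates on the axis. By \eqref{eq:linaxis} and \eqref{eq:kinetic}, $\lim\delta/L$ is at most the average, with weight $\beta r$, of
\begin{multline*}
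 \Bigl[\frac{4(\tau(r)+\tau(-r))}r-4\int_{-r}^r\bigl((\sqrt\tau)'\bigr)^2-4\int_{-1/r}^{1/r}\bigl((\sqrt{\tilde\tau})'\bigr)^2\Bigr]\\
 +\sum_\pm\Bigl[2y[w_\pm](r)-\frac14\int_{B_r}(\Delta w_\pm)^2-\frac14\int_{B_{1/r}}(\Delta\tilde w_\pm)^2\Bigr].
\end{multline*}
For smooth $w_\pm,\tilde w_\pm$, the second bracket is the coefficient of $t^2$ in $4\pi-\W$ along a deformation of the round sphere $P_\pm\cup\{\infty\}$. It is therefore non-positive, and this persists in $W^{2,2}$. For the first bracket we use
\[
 4\bigl((\sqrt\tau)'\bigr)^2\dd s=\bigl(4U'^2-U^2+(2U^2\tan\tfrac\varphi2)'\bigr)\dd\varphi .
\]
The boundary terms cancel, and we obtain
\begin{equation}\label{eq:energy}
 0<\lim\frac\delta L\leq\int_0^{2\pi}(U^2-4U'^2)\dd\varphi .
\end{equation}
By Wirtinger's inequality, this integral is non-positive for any periodic function with a zero. Hence $U>0$. Put $I=\int_0^{2\pi}U^{-2}$ and $\vartheta(\varphi)=\frac\pi I\int_0^\varphi U^{-2}$. Applying the same fact to $U|\sin\vartheta|$ and $U|\cos\vartheta|$ and adding, we get the classical inequality
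\begin{equation}\label{eq:santalo}
 \int_0^{2\pi}(U^2-4U'^2)\dd\varphi\leq\frac{4\pi^2}I .
\end{equation}

\emph{Step 5: the size of the handles.}
Let $y\in\Sigma$ be bounded and $L\leq\rho\to0$. Suppose that $(\Sigma-y)/\rho$ converges to a limit $M$ of density two at infinity. Then $y$ tends to a point $s_0$ of the axis. In this step all quantities are centred at $y$. By \eqref{eq:order}, $Q(r)\leq CL(1+r)$. So Lemma~\ref{lem:decay} gives $T(r)\leq C\rho/r$ for $\rho\leq r\leq1$. Between the scales $\Lambda\rho$ and $1$, the minimising pairs therefore move by at most $C\Lambda^{-1/2}$. It follows that $M$ is a Scherk surface or a sum of two planes, and that its angle is $\theta$.

Now let $\rho=L$, and let $\tau_M$ be the tension of $M$, which is zero for two planes. Summing Lemma~\ref{lem:almost} over dyadic scales gives
\[
 Y(R)\leq Y(\Lambda L)+CL(\Lambda^{-\gamma}+R^\gamma)\qquad\text{for }R=2^j\Lambda L\leq1 .
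\]
By \eqref{eq:scherkD}, $\lim Y(\Lambda L)/L$ tends to $8\tau_M\int\phi$ as $\Lambda\to\infty$. On the other hand, $x\cdot n$, $(x-y)\cdot n$ and $n_2$ are all $O(\sqrt L)$ in $L^2(B_1(y))$, so $|y^\perp|\leq C\sqrt L$. Together with \eqref{eq:near} this gives, for fixed $r$,
\[
 \liminf\Bigl(\frac{rD(r)}L\Bigr)^{1/2}\geq\Bigl(r\int_{r<|s-s_0|<1}\frac{4\tau(s)}{(s-s_0)^2}\dd s\Bigr)^{1/2}-C\sqrt r .
\]
The right side tends to $\sqrt{8\tau(s_0)}$ as $r\to0$. Keep $R$ comparable to a fixed small number along the sequence, and then let this number tend to zero. We conclude that $\tau_M\geq\tau(s_0)>0$. In particular, $M$ is a Scherk surface.

\emph{Step 6: the genus.}
Let $E$ be the set of $x\in\Sigma\cap\overline{B_1}$ with $\int_{B_{\Lambda L}(x)}|A|^2\geq1$. By Lemma~\ref{lem:cacc},
\[
 L\int_{\overline{B_1}\setminus E}|A|^2\dd\mu\leq C\Lambda^{-2}+o(1).
\]
At points of $E$, a limit at scale $L$ cannot be a single plane. By Step~5 it is a Scherk surface of angle $\theta$ and tension $\tau_M\geq\tau(s_0)$. For fixed $\Lambda$ these limits form a compact family. By Lemma~\ref{lem:tension}, on such a surface the ratio of $\int|A|^2$ to $\int n_2^2$ over a period is $8\Ent(\theta)/\tau_M^2$.

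Write $B(x)=B_{KL}(x)$. Given $\eta>0$, for $K$ large and far enough along the sequence we thus have
\[
 \int_{B(y)}|A|^2\dd\mu\leq(1+\eta)\,\frac{8\Ent(\theta)}{L^2\,\tau(y\cdot\mathbf e_2)^2}\int_{B(x)}n_2^2\dd\mu
 \qquad\text{whenever }x\in E,\ y\in B(x).
\]
By Fubini's theorem,
\[
 \int_E|A|^2\dd\mu=\int n_2^2(y)\int_{E\cap B(y)}\frac{|A|^2(x)\dd\mu(x)}{\int_{B(x)}n_2^2\dd\mu}\dd\mu(y).
\]
Only points $y$ approaching the axis contribute. Hence
\[
 \limsup L\int_{\overline{B_1}}|A|^2\dd\mu\leq8\Ent(\theta)\int_{-1}^1\frac{\mathrm ds}\tau .
\]
Add the same estimate for the inverted surface. Since $\mathrm ds/\tau=\mathrm d\varphi/U^2$ and $\int|A^\circ|^2=8\pi g+O(1)$, we get $\limsup gL\leq\Ent(\theta)I/\pi$. With \eqref{eq:energy} and \eqref{eq:santalo}, this proves \eqref{eq:main}.

\emph{Step 7: the shape.}
The original surfaces are similar to inversions of $\Sigma$ at points $p\notin\Sigma$. Exchanging $0$ and $\infty$ if necessary, we may assume $|p|\leq1$. Put $\rho=\dist(p,\Sigma)$, and let $M$ be the limit of $(\Sigma-p)/\rho$. If $\rho\not\to0$, then $M$ consists of two planes of angle $\theta$. Suppose that $\rho\to0$ and that $M$ is not a single plane. Then $\rho\geq L/C$, since otherwise a limit at scale $L$ would have a point of density two, contrary to Step~5. By the first part of that step, $M$ is a Scherk surface or a sum of two planes, of angle $\theta$. Now \eqref{eq:AV} gives the last assertion of the theorem.
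\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:canham}]
Suppose that $K\in\cK_\theta$ has $\iso(K)>\sigma$. For large $g$, the surfaces of Lemma~\ref{lem:comparison} have M\"obius images with ratio greater than $\sigma$. Since $\beta_g$ is non-decreasing \cite{MS}, taking the supremum over such $\theta$ gives
\[
 \liminf_{g\to\infty}g\bigl(8\pi-\beta_g(\sigma)\bigr)\geq4\pi\Ent(\Theta(\sigma+))>0 .
\]
So both parts of Theorem~\ref{thm:main} apply to every subsequence of $(f_g)$. The limit has ratio $\sigma$, and is therefore not a round sphere. It lies in some $\cK_\theta$, and $\theta\leq\Theta(\sigma)$ by the definition of $\Theta$. As $\Ent$ is strictly increasing on $[0,\pi/2]$, \eqref{eq:main} gives the upper bound in (i), and also $\theta\geq\Theta(\sigma+)$.

Finally let $v<\min\{v_0,5/8\}$. By Lemma~\ref{lem:volume}, $\Theta(\sigma)=2\arcsin a$ with $a$ as in \eqref{eq:cubic}, and this is continuous in $\sigma$. By the same lemma, up to similarity the only member of $\cK_{\Theta(\sigma)}$ with ratio $\sigma$ consists of two unit spheres whose centres have distance $2a$. Thus (ii) follows from (i).
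\end{proof}

\end{document}
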